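\documentclass[12pt,reqno]{amsart}

\usepackage[english]{babel}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{example}[defi]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}

\def\IN{\mathbb{N}}
\def\R{\mathcal{R}_{\mathrm{wtt}}}
\def\leqw{\leq_{\mathrm{wtt}}}
\newcommand{\dg}[1]{\mathbf{#1}}
\newcommand{\tup}[1]{\overline{\mathbf{#1}}}
\newcommand{\res}{\mathbin{\restriction}}
\newcommand{\claim}[1]{\par\smallskip\emph{Claim #1.}}
\newcommand{\cproof}{\par\smallskip\emph{Proof.} }
\newcommand{\cqed}{\hfill$\Diamond$\par\smallskip}

\begin{document}

\title[Biinterpretability for the c.e.\ wtt-degrees]{The c.e.\ weak truth-table degrees are biinterpretable with arithmetic\\ using parameters}
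\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whether a c.e.\ set or a left-computable number is regainingly approximable depends only on its weak truth-table degree. We ask which properties of this kind can be recovered from the partial order $\R$ of the c.e.\ weak truth-table degrees, and we show that, given finitely many parameters, all arithmetical ones can. More precisely, $\R$ is biinterpretable with first-order arithmetic with parameters. It follows that $\R$ has a finite automorphism base, that its automorphism group is countable, and that it is a prime model of its theory. A relation on $\R$ is definable without parameters if and only if it is arithmetical and invariant under automorphisms. The proof combines a refined splitting of c.e.\ sets into regainingly approximable sets with a new method for defining sequences of degrees.

\smallskip
\noindent
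{\bf Keywords:} computably enumerable sets; weak truth-table degrees; biinterpretability; automorphism bases; splitting; regaining approximability

\smallskip
\noindent
{\bf AMS classification:} 03D25, 03D30, 03D35, 03D78
\end{abstract}

\maketitle

\section{Introduction}

A real number $\alpha$ is \emph{left-computable} if it is the limit of a computable nondecreasing sequence $(a_n)_n$ of rationals. Hertling, H\"olzl and Janicki~\cite{HHJ} call it \emph{regainingly approximable} if the sequence can be chosen so that $\alpha-a_n<2^{-n}$ infinitely often. For a c.e.\ set $C$, read as a binary expansion, they show that this amounts to the following property of any one computable enumeration $(C[s])_s$ of~$C$: for some computable increasing function~$r$,
\begin{equation}
\label{eq:regaining}
C[r(n)]\res n=C\res n\quad\text{for infinitely many } n. \tag{$\ast$}
\end{equation}
They also show that some c.e.\ sets lack this property, although every c.e.\ Turing degree has a member that enjoys it. So Turing degrees do not register this aspect of the speed of an enumeration.

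The situation changes once access to the oracle is bounded. A set $B$ is \emph{weak truth-table reducible} to $C$, written $B\leqw C$, if $B$ can be computed from $C$ with a computable bound on the size of the queries. Let $\R$ be the partial order of the weak truth-table degrees of c.e.\ sets. The binary expansion of a left-computable number in $[0,1]$ has the same degree as the c.e.\ set of dyadic rationals below it, so $\R$ is also the degree structure of these numbers.

\begin{example}
\label{example:regaining}
Regaining approximability is inherited downwards in~$\R$. To see this, let $B$ be c.e.\ and reducible to $C$ with an increasing computable bound~$\gamma$, and let $C$ and $r$ satisfy~\eqref{eq:regaining}. Choose a computable increasing function $r'$ such that $r'(n)\geq r(\gamma(n+1))$ and such that at stage $r'(n)$ the reduction appears correct on all inputs below~$n$. If $C[r(m)]\res m=C\res m$ and $\gamma(n)\leq m<\gamma(n+1)$, then these computations are final, whence $B[r'(n)]\res n=B\res n$. This happens for infinitely many~$n$. By the characterization in~\cite[Section~4]{HHJ}, the same argument applies to binary expansions of left-computable numbers.
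\end{example}

One would like to know whether this class of degrees, or any other class described in terms of enumerations, can be recovered from the order alone. The strongest possible answer is expressed by the following notion, where $(W_e)_e$ is the usual list of the c.e.\ sets.

\begin{defi}
\label{definition:biinterpretable}
The structure $\R$ is \emph{biinterpretable with arithmetic with parameters} if there are distinct degrees $\dg n_0,\dg n_1,\ldots$ such that the set $\{\dg n_e\colon e\in\IN\}$, the operations $(\dg n_i,\dg n_j)\mapsto\dg n_{i+j}$ and $(\dg n_i,\dg n_j)\mapsto\dg n_{i\cdot j}$, and the map $\dg n_e\mapsto\deg W_e$ are all first-order definable in $\R$ from finitely many parameters.
\end{defi}

\begin{theorem}
\label{theorem:main}
$\R$ is biinterpretable with arithmetic with parameters.
\end{theorem}

For the c.e.\ Turing degrees, the corresponding statement is the version with parameters of the biinterpretability conjecture of Harrington and of Slaman and Woodin, which to our knowledge is open. There, Nies, Shore and Slaman~\cite{NSS} obtained biinterpretability up to the double jump, and Nies~\cite{Nie2003} obtained it with parameters for the cone above any nonzero degree. Slaman and Soskova~\cite{SS} proved it with parameters for the $\Delta^0_2$ Turing degrees, and a recent preprint~\cite{OAI} proves that the structure of all Turing degrees is rigid. For the lattice of c.e.\ sets the statement is false, since that lattice has $2^{\aleph_0}$ automorphisms even modulo finite sets (see Soare~\cite[Chapter~XV]{Soa1987}).

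The closest earlier results on $\R$ are those of Ambos-Spies, Nies and Shore~\cite{ANS}, who showed that its theory is undecidable, and of Nies~\cite{Nie2001}, who developed a theory of parameter definable subsets and interpreted $(\IN,+,\cdot)$ without parameters. What Theorem~\ref{theorem:main} adds is a definable map from a copy of arithmetic onto the whole structure. We are not aware of an earlier result of this kind for the c.e.\ degrees under any of the classical reducibilities.

We proceed in the following steps.
\begin{itemize}
\item
Section~\ref{section:notation} fixes notation and collects three standard lemmas.
\item
Section~\ref{section:splitting} refines the theorem of~\cite{HHJ} that c.e.\ sets split into two regainingly approximable sets. If $\dg a$ is the degree of a set that permits promptly, then the degrees of the two halves can be made recognizable from their lower bounds in $[\dg 0,\dg a]$.
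\item
Section~\ref{section:tags} contains the main construction. It attaches to each tuple in a given sequence a c.e.\ set, called its tag, which cannot be split without either keeping the whole tuple on one side or creating a common lower bound outside $[\dg 0,\dg a]$.
\item
In Section~\ref{section:biinterpretability} we use tags to define an enumeration of $[\dg 0,\dg a]$, and we deduce Theorem~\ref{theorem:main}.
\item
In Section~\ref{section:consequences} we characterize the definable relations and show that $\R$ has a finite automorphism base and is a prime model. In particular, regaining approximability and Turing reducibility are definable in $\R$ with parameters.
\end{itemize}
We do not eliminate the parameters. As we shall see, this is possible if and only if $\R$ is rigid, and we leave that question open.

\section{Notation and Standard Facts}
\label{section:notation}

Our general reference is Soare~\cite{Soa1987}. We write $\langle\cdot,\cdot\rangle$ for Cantor's pairing function and iterate it for longer tuples; note that $\langle m,n\rangle\geq m,n$. If $X$ is being enumerated, then $X[s]$ is the finite part enumerated before stage~$s$, and a number \emph{enters $X$ at stage $s$} if it lies in $X[s+1]\setminus X[s]$. At most one number enters any $W_i$ at any stage. We identify sets with their characteristic functions and put $X\res n:=X\cap\{0,\ldots,n-1\}$.

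From now on, ``reducible'' refers to $\leqw$, and ``degree'' means an element of~$\R$. Degrees are printed in boldface. The join of two degrees is given by $\deg X\vee\deg Y=\deg(X\oplus Y)$, and tuples of degrees are compared coordinatewise.

We fix an effective list of all pairs $(\Gamma_k,\gamma_k)$ of an oracle machine and a partial computable function. The value $\Gamma_k(X;n)$ is defined if $\gamma_k(n)$ is defined and the machine halts on input $n$ with oracle $X$, asking only about numbers below $\gamma_k(n)$. The value $\Gamma_k(X;n)[s]$ is defined if all of this happens within $s$ steps with oracle $X[s]$, and moreover $\gamma_k(n)<s$. Thus a computation seen at stage $s$ survives as long as $X\res s$ does not change.

The first lemma is due to Lachlan (see Stob~\cite{Sto1983}).

\begin{lem}
\label{lemma:distributive}
If $Z,U,V$ are c.e.\ and $Z\leqw U\oplus V$, then $Z$ is the disjoint union of c.e.\ sets $Z_0\leqw U$ and $Z_1\leqw V$. Consequently, if $\dg z\leq\dg u_0\vee\dots\vee\dg u_m$, then $\dg z=\dg z_0\vee\dots\vee\dg z_m$ for some $\dg z_i\leq\dg u_i$.
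\end{lem}

\begin{proof}
Let $Z=\Gamma_k(U\oplus V)$. Compute stages $s_0<s_1<\cdots$ such that at stage $s_t$ this equation appears correct for all inputs $n\leq t$. Put $n$ into $Z_0$ if $n\in Z[s_n]$. Any other $n\in Z$ lies in $Z[s_{t+1}]\setminus Z[s_t]$ for some $t\geq n$, and then $U$ or $V$ changes below $\gamma_k(n)$ between these two stages. Put $n$ into $Z_0$ if $U$ does, and into $Z_1$ otherwise. Then $U\res\gamma_k(n)$ determines a stage after which $n$ cannot enter~$Z_0$, and likewise for $V$ and~$Z_1$. The second assertion follows by induction, since the degree of a disjoint union of two c.e.\ sets is the join of their degrees.
\end{proof}

\begin{lem}
\label{lemma:listing}
From indices of c.e.\ sets $U,V$ one can compute a uniformly c.e.\ sequence whose members are exactly the c.e.\ sets reducible to both $U$ and~$V$.
\end{lem}

\begin{proof}
For each triple $(i,k,l)$ take the union of those $W_i[s]$ for which the length of agreement between $W_i$, $\Gamma_k(U)$ and $\Gamma_l(V)$ reaches a new maximum at stage~$s$. As the bounds on the queries do not move, this length is unbounded if and only if $W_i=\Gamma_k(U)=\Gamma_l(V)$. In that case the union is $W_i$, and otherwise it is finite.
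\end{proof}

The last lemma is the Friedberg--Muchnik construction with permitting. We recall the proof because we need its uniformity.

\begin{lem}
\label{lemma:independent}
From an index of a c.e.\ set $A$ one can compute a uniformly c.e.\ sequence $(N_e)_e$ of sets reducible to $A$ such that, if $A$ is undecidable, then $N_e\not\leqw\bigoplus_{i\neq e}N_i$ for all~$e$.
\end{lem}

\begin{proof}
Requirement $\langle e,k\rangle$ asks that $N_e\neq\Gamma_k(\bigoplus_{i\neq e}N_i)$. Unless it is currently marked as satisfied, it wishes to take at stage $s$ the first of the following actions that is available.
\begin{itemize}
\item If it has a realized witness $w$ and a number $\leq w$ enters $A$ at stage~$s$, it puts $w$ into $N_e$ and is marked as satisfied.
\item If it has no unrealized witness, it picks a new witness $w>s$ that has never been picked before.
\item If its unrealized witness $w$ satisfies $\Gamma_k(\bigoplus_{i\neq e}N_i;w)[s]=0$, it declares $w$ realized.
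\end{itemize}
The least requirement $\leq s$ that wishes to act does so, and all larger ones lose their witnesses and marks. Clearly $A\res(w+1)$ decides whether $w\in N_e$.

Let $A$ be undecidable, and consider a requirement after all smaller ones have stopped acting. If it acted infinitely often, it would realize arbitrarily large witnesses $w$, after which $A\res w$ never changes; so $A$ would be decidable. Hence it ends up either marked as satisfied, with the relevant computation preserved, or with a permanently unrealized witness. In both cases it is met.
\end{proof}

\section{Splitting into Closed Degrees}
\label{section:splitting}

The aim of this section is to reduce the task of identifying an arbitrary degree to that of identifying the degrees below a single degree~$\dg a$. We use a form of prompt permitting, a notion that goes back to Maass~\cite{Maa1982} and to Ambos-Spies, Jockusch, Shore and Soare~\cite{AJSS}.

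\begin{defi}\,
\begin{enumerate}
\item
A c.e.\ set $A$, given with a computable enumeration, \emph{permits promptly} if every infinite $W_i$ has infinitely many elements $n$ such that some number $\leq n$ enters $A$ at the stage at which $n$ enters~$W_i$.
\item
A degree $\dg x$ is \emph{$\dg a$-closed} if for every $\dg z\not\leq\dg x$ there is a common lower bound $\dg y$ of $\dg z$ and $\dg a$ with $\dg y\not\leq\dg x$.
\end{enumerate}
\end{defi}

Being $\dg a$-closed is a first-order property of $\dg x$ and $\dg a$. It is immediate from the definition that two $\dg a$-closed degrees with the same lower bounds in $[\dg 0,\dg a]$ are equal.

\begin{theorem}
\label{theorem:splitting}
Suppose that $A$ permits promptly, and let $\dg a:=\deg A$. Then every c.e.\ set $C$ is the disjoint union of two regainingly approximable c.e.\ sets $C_0,C_1$ of $\dg a$-closed degree.
\end{theorem}

\begin{proof}
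We follow the pattern of Sacks' Splitting Theorem~\cite{Sac1963}. Besides $C_0$ and $C_1$ we enumerate sets $Y_{i,z}$, for $i<2$ and $z\in\IN$, that are reducible to both $W_z$ and~$A$. We arrange the following requirements, for $i<2$ and $z,k,j\in\IN$, in one computable priority list:
\begin{align*}
\mathcal S_{i,z,k}\colon&\quad Y_{i,z}=\Gamma_k(C_i)\ \Rightarrow\ W_z\leqw C_i,\\
\mathcal G_{i,j}\colon&\quad (\exists s>j)\ C_i[s]\res s=C_i\res s.
\end{align*}
We call $i$ the \emph{side} of these requirements. Each requirement holds at most one restraint at a time.

To ask for permissions, $\rho=\mathcal S_{i,z,k}$ enumerates a set $U_\rho$. We may use a computable function $h$ such that $W_{h(\rho)}=U_\rho$, and such that a number put into $U_\rho$ at stage $s$ enters $W_{h(\rho)}$ at some stage $t\geq s$. This is the usual slowdown argument~\cite[Chapter~XIII]{Soa1987}. Namely, run the construction with an arbitrary index for~$h$, and let $W_{h'(\rho)}$ consist of those $n$ that are put into $U_\rho$ at a stage $s$ with $n\notin W_{h(\rho)}[s]$. By the Recursion Theorem we may assume that $h'=h$. No number will be put into $U_\rho$ twice, so $h$ has the required properties.

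\smallskip

Assume that at most one number enters $C$ per stage. Stage $s$ consists of two steps.
\begin{enumerate}
\item
Consider those of the first $s$ requirements that hold no restraint. Each $\mathcal G_{i,j}$ among them with $j<s$ imposes the restraint~$s$. Each $\rho=\mathcal S_{i,z,k}$ among them checks whether a number $n$ with
\[\Gamma_k(C_i;\langle k,n\rangle)[s]=0\]
enters $W_z$ at stage~$s$. If so, it puts $n$ into $U_\rho$ and computes the stage $t\geq s$ at which $n$ enters $W_{h(\rho)}$. If some number $\leq n$ enters $A$ at stage~$t$, then $\rho$ puts $\langle k,n\rangle$ into $Y_{i,z}$ and imposes the restraint~$s$.
\item
Suppose that $x$ enters $C$ at stage~$s$. If no restraint exceeds~$x$, put $x$ into~$C_0$. Otherwise take the first requirement whose restraint exceeds~$x$, say of side~$i$. Put $x$ into $C_{1-i}$ and cancel the restraints of all later requirements.
\end{enumerate}

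We now check that this works.

\claim{1} $Y_{i,z}$ is reducible to $W_z$ and to~$A$.

\cproof
The number $\langle k,n\rangle$ can enter $Y_{i,z}$ only at the stage at which $n$ enters~$W_z$, and only at a stage $s$ with $A[s]\res(n+1)\neq A\res(n+1)$.
\cqed

\claim{2} Every requirement imposes only finitely many restraints. If a requirement of side $i$ imposes a restraint $s$ that is never cancelled, then $C_i[s]\res s=C_i\res s$.

\cproof
By induction, the restraints of all earlier requirements are bounded. Only a number below this bound can cause a cancellation, which gives the first assertion. The second one is immediate from step~(2).
\cqed

In particular, every $\mathcal G_{i,j}$ is met. So $C_0$ and $C_1$ satisfy~\eqref{eq:regaining} with the identity function for~$r$.

\claim{3} Every $\rho=\mathcal S_{i,z,k}$ is met.

\cproof
The set $U_\rho$ is finite, as otherwise prompt permitting would make $\rho$ impose infinitely many restraints. Assume that $Y_{i,z}=\Gamma_k(C_i)$. A permanent restraint of $\rho$ would preserve a disagreement. So there is a stage $s_0$ from which on $\rho$ is considered in step~(1) at every stage.

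Let $n\notin U_\rho$. Then $\langle k,n\rangle\notin Y_{i,z}$. Using $C_i\res\gamma_k(\langle k,n\rangle)$ we can therefore find a stage $s_1\geq s_0$ with $\Gamma_k(C_i;\langle k,n\rangle)[s]=0$ for all $s\geq s_1$. If $n$ entered $W_z$ at such a stage, it would be put into~$U_\rho$. Hence $n\in W_z$ if and only if $n\in W_z[s_1]$.
\cqed

Thus, whenever $W_z\not\leqw C_i$, the set $Y_{i,z}$ is reducible to $W_z$ and to $A$ but not to~$C_i$.
\end{proof}

Taking $C=\emptyset$ shows that $\dg 0$ is $\dg a$-closed. In particular, a set that permits promptly is undecidable.

\section{Tags}
\label{section:tags}

We now come to the construction on which our coding rests. It will be applied to quadruples of sets, so the letter $c$ always ranges over $\{0,1,2,3\}$. For $g\in\IN$ let $B_{g,c}:=\{\langle g,c,y\rangle\colon y\in\IN\}$. For $F\subseteq\IN$ and $H\subseteq\{0,1,2,3\}$ let $B_{F,H}$ be the union of the $B_{g,c}$ with $g\in F$ and $c\in H$. Given a set $T$, we write
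\[ T_{g,c}:=T\cap B_{g,c},\qquad T_{F,H}:=T\cap B_{F,H},\qquad T_g:=\bigcup_{c}T_{g,c}. \]

\begin{theorem}
\label{theorem:tags}
From an index of a uniformly c.e.\ family $(X_{g,c})_{g,c}$ one can compute enumerations of sets $A$ and $T$ with the following properties.
\begin{enumerate}
\item
$A$ permits promptly.
\item
Let $F,G\subseteq\IN$ be disjoint and decidable, and let $H\subseteq\{0,1,2,3\}$. Every c.e.\ set reducible to both $T_{F,H}$ and $T_{G,H}$ is reducible to a join of finitely many sets $X_{g,c}$ with $g\in F\cup G$ and $c\in H$.
\item
Let $T_g$ be the disjoint union of c.e.\ sets $V_0$ and $V_1$, and suppose that every c.e.\ set reducible to both $V_0$ and $V_1$ is reducible to~$A$. Then there is a $d<2$ such that $X_{g,c}\leqw V_d\cap B_{g,c}$ for all~$c$.
\end{enumerate}
\end{theorem}

We call $T_g$ the \emph{tag} of the quadruple $(X_{g,c})_c$. Applying (3) with $V_0=T_g$ and $V_1=\emptyset$ shows that $X_{g,c}\leqw T_{g,c}$.

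\begin{proof}
We first explain the idea. For (2) we use the minimal pair method of Lachlan~\cite{Lac1966} and Yates~\cite{Yat1966}, much as in the construction of exact pairs in~\cite{ANS}: after changing one tag, we wait for computations to recover before we change another.

For (3), think of a splitting of $T_g$ as an opponent who gives one of two colours to each number that we enumerate. Whenever an element appears in some $X_{g,c}$, we want to enumerate a code for it, and we want one colour to receive codes for all elements. So we first enumerate a test number, look at its colour, and then quickly enumerate a code that this colour still lacks. If the opponent switches colours, both halves have changed at nearly the same time. As in Lachlan's nondiamond and nonbounding theorems~\cite{Lac1966,Lac1979}, this lets us change a common lower bound $Y$ of the two halves. Since $Y$ is reducible to~$A$, the set $A$ then has to change as well. But we build $A$ ourselves, and we can bound in advance how often it comes to the opponent's aid. It suffices to keep one more code in reserve than this bound.

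\medskip

\emph{The tree.}
Nodes are finite binary strings, and $\sqsubseteq$ is the prefix relation. A node $\sigma$ is \emph{left} of $\sigma'$, and $\sigma'$ is \emph{right} of~$\sigma$, if $\rho0\sqsubseteq\sigma$ and $\rho1\sqsubseteq\sigma'$ for some~$\rho$.
\begin{itemize}
\item
A node of length $3\langle k,l\rangle$ is a \emph{comparer} for $\Gamma_k$ and $\Gamma_l$.
\item
A node of length $3p+1$, where $p=\langle g,i_0,i_1\rangle$, is a \emph{supervisor} for the tag $T_g$ and the sets $W_{i_0},W_{i_1}$.
\item
Let $\sigma$ have length $3\langle p,k\rangle+2$, and let $\tau$ be its prefix of length $3p+1$. If $\tau0\sqsubseteq\sigma$, then $\sigma$ is a \emph{worker} of $\tau$ for~$\Gamma_k$. Otherwise $\sigma$ is \emph{idle}.
\end{itemize}
A worker only enumerates numbers into the tag of its supervisor.

\smallskip

\emph{Runs and attempts.}
Let $\sigma$, $\tau$, $g$, $i_0$, $i_1$ be as above. The activity of the worker $\sigma$ is divided into \emph{runs}; a run that starts at stage $b$ is denoted by $(\sigma,b)$. For each possible run $(\sigma,b)$ we computably reserve
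\begin{itemize}
\item \emph{tests} $m_0<m_1<\cdots$ in $B_{g,0}$, and
\item for each $d<2$ and $x\in\IN$ a set $I_{d,x}\subseteq B_{g,\,x\bmod 4}$ of $b+x+1$ \emph{slots}.
\end{itemize}
All of these numbers exceed~$b$. No number is reserved twice, and we can compute whether and for which purpose a given number is reserved.

A run makes a sequence of \emph{attempts}. It \emph{opens} attempt $q$ by enumerating $m_q$ into~$T$. When the attempt is \emph{closed}, one slot smaller than $m_q$ may be \emph{released}, that is, enumerated into~$T$. We count this as an enumeration by the run, although it is carried out by the supervisor.

\smallskip

\emph{Colours.}
A number enumerated by a worker of $\tau$ receives a colour at the first stage $s$ at which it lies in $T[s]\cap(W_{i_0}[s]\cup W_{i_1}[s])$. This colour, which it keeps forever, is the least $d$ such that the number lies in $W_{i_d}[s]$. Let $Y_\tau[s]$ be the set of all tests $m$ of workers of $\tau$ such that a slot has been released in the attempt opened by~$m$, and such that by stage $s$ this slot and $m$ have received different colours. Then $Y_\tau:=\bigcup_sY_\tau[s]$ is c.e.

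The elements of the c.e.\ set $X_g:=\{4n+c\colon c<4,\ n\in X_{g,c}\}$ are called \emph{items}. We order them according to their appearance in a fixed enumeration. For a given run, an item $x$ is \emph{$d$-served} once a slot in $I_{d,x}$ has received the colour~$d$. The \emph{current $d$-item} at stage $s$ is the first item in $X_g[s]$ that is not yet $d$-served, if there is one.

\smallskip

\emph{Restraints.}
Numbers are put into $A$ by requirements $\mathcal P_y$, $y\in\IN$, each of which acts at most once. A \emph{restraint $t$ of rank $j$} forbids all $\mathcal P_y$ with $y\geq j$ to enumerate numbers below~$t$ from then on. Restraints are never cancelled.

\smallskip

\emph{Stage $s$.}
We walk along the tree, starting at the root. If we visit a node of length~$s$, the walk stops. At a shorter node we proceed according to its type.
\begin{itemize}
\item
\emph{Comparer $\nu$ for $\Gamma_k$ and $\Gamma_l$.} Let $\ell$ be the largest number $\leq s$ such that $\Gamma_k(T;x)[s]$ and $\Gamma_l(T;x)[s]$ are defined and equal for all $x<\ell$. If $\ell$ exceeds all values found at earlier visits to~$\nu$, go to~$\nu0$. Otherwise go to~$\nu1$.
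\item
\emph{Supervisor $\tau$.} If no worker of $\tau$ has an open attempt, go to~$\tau0$. If there is an open attempt whose test has no colour yet, go to~$\tau1$. Otherwise let the open attempt belong to the run $(\sigma,b)$, let $t$ be the stage at which it was opened, and let $m$ be its test and $d$ the colour of~$m$. Check whether
\begin{itemize}
\item $A[s]\res t=A[t]\res t$,
\item the run has a current $d$-item $x$, and
\item $I_{d,x}\setminus T[s]$ has an element smaller than~$m$.
\end{itemize}
If so, release the least such element and impose the restraint $t$ of rank $b+x$. In either case, close the attempt and stop the walk.
\item
\emph{Worker $\sigma$ of $\tau$ for $\Gamma_k$.} If $\sigma$ has no run in progress, start one. Let $(\sigma,b)$ be the run in progress and $q$ the number of attempts it has opened. Check whether
\begin{itemize}
\item $\sigma$ did not open an attempt at its previous visit,
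\item all numbers enumerated by the run have colours, and
\item $\Gamma_k(A;x)[s]=Y_\tau[s](x)$ for all $x\leq m_q$.
\end{itemize}
If so, open attempt~$q$, impose the restraint $s$ of rank $b+\lfloor q/2\rfloor$, and stop the walk. Otherwise go to~$\sigma0$.
\item
\emph{Idle node $\sigma$.} Go to $\sigma0$.
\end{itemize}
After the walk, end the runs of all workers right of the last visited node, and close their open attempts without a release.

Finally, consider every $y=\langle i,j\rangle\leq s$ such that $\mathcal P_y$ has not yet acted. Let $w$ be the least number of the form $\langle y,v\rangle$ that is at least as large as all restraints of rank $\leq y$. If a number $n\geq w$ enters $W_i$ at stage~$s$, then $\mathcal P_y$ acts by putting $w$ into~$A$.

\medskip

We turn to the verification. At most one number enters $T$ per stage, and this happens at the last node of the walk. A worker of $\tau$ can open an attempt only at a stage at which $\tau0$ is visited. Hence the workers of $\tau$ never have more than one open attempt between them, and the instructions are unambiguous.

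\claim{1} There is an infinite binary sequence $f$ such that every $\nu\sqsubseteq f$ is visited infinitely often, while nodes left of $\nu$ are visited at only finitely many stages.

\cproof
It suffices to show that a node visited infinitely often has a child with the same property; then we always choose the leftmost such child. This is clear for comparers and idle nodes. A worker does not open attempts at two consecutive visits. After a supervisor has closed an attempt, it finds no open attempt at its next visit.
\cqed

It follows that the workers left of any $\nu\sqsubseteq f$ enumerate only finitely many numbers altogether. It also follows that every worker on $f$ has only finitely many runs, the last of which never ends.

\claim{2} Property (1) holds.

\cproof
Fix $y$. Restraints of rank $\leq y$ stem from the finitely many runs started by stage~$y$. Within such a run they stem from tests $m_q$ with $\lfloor q/2\rfloor\leq y$ or from slots in sets $I_{d,x}$ with $x\leq y$. So there are only finitely many of them, and the number $w$ considered by $\mathcal P_y$ is eventually constant. If $W_i$ is infinite, then every $\mathcal P_{\langle i,j\rangle}$ therefore acts, and it does so at a stage $\geq j$. This yields infinitely many elements of $W_i$ as required.
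\cqed

\claim{3} Let $E$ be the set of numbers enumerated by a single run for the tag~$T_g$. Then $E\cap B_{g,c}\leqw X_{g,c}$ for all~$c$.

\cproof
The run enumerates either finitely many or all of its tests, so the tests in $E$ form a decidable set. Now fix $d<2$ and consider the slots in $E\cap\bigcup_xI_{d,x}$. We may assume that there are infinitely many of them. Then infinitely many items are the current $d$-item at some time, so every item is eventually $d$-served. To decide whether a slot $r\in I_{d,4n+c}$ lies in~$E$, ask whether $n\in X_{g,c}$. If not, then $r\notin E$. If so, wait until the item $4n+c$ is $d$-served; after that, $r$ cannot be released any more.
\cqed

\claim{4} Let $\nu$ be a comparer, and let $s<s'$ be consecutive stages at which $\nu0$ is visited. At most one worker extending $\nu0$ enumerates numbers during the stages $s,\ldots,s'-1$.

\cproof
Suppose that a worker $\sigma\sqsupseteq\nu0$ enumerates a number at a stage strictly between $s$ and~$s'$. As $\nu0$ is not visited then, this number is a slot released by the supervisor $\tau$ of~$\sigma$, and $\tau0\sqsubseteq\nu$. At stage $s$ the walk passed through~$\tau0$, so at that moment no worker of $\tau$ had an open attempt. The attempt in question was thus opened afterwards at a visit to~$\sigma$, which can only have been at stage $s$ itself. Hence $\sigma$ is the unique worker that enumerated a number at stage~$s$.
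\cqed

\claim{5} Property (2) holds.

\cproof
Let $Z$ be reducible to $T_{F,H}$ and to $T_{G,H}$. Choose $k$ and $l$ with $Z=\Gamma_k(T)=\Gamma_l(T)$ such that $\Gamma_k$ only ever asks about numbers in $B_{F,H}$, and $\Gamma_l$ only about numbers in~$B_{G,H}$. Let $\nu\sqsubseteq f$ be the comparer for $\Gamma_k$ and~$\Gamma_l$. The values $\ell$ found by $\nu$ tend to infinity, so $\nu0\sqsubseteq f$. Let $E$ be the set of numbers in $B_{F\cup G,H}$ that are enumerated by workers $\sigma\sqsubseteq\nu$. These workers have finitely many runs, so by Claim~3 it suffices to prove $Z\leqw E$.

Fix a stage $s_0$ from which on no worker left of $\nu$ enumerates anything. Given~$x$, let $u:=\max\{\gamma_k(x),\gamma_l(x)\}$. Using $E\res u$, find a stage $s_1\geq s_0$ with $E\res u\subseteq T[s_1]$ at which $\nu$ finds a value $\ell>x$ and $\nu0$ is visited. Then $u<s_1$. All runs of workers right of $\nu0$ are ended at stage~$s_1$, and later runs use only numbers above~$s_1$. So every number below $u$ in $B_{F\cup G,H}$ that enters $T$ at a stage $\geq s_1$ comes from a worker extending~$\nu0$.

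By Claim~4, between two consecutive visits to $\nu0$ all such numbers belong to a single tag. As $F$ and $G$ are disjoint, one of the computations $\Gamma_k(T;x)$ and $\Gamma_l(T;x)$ survives from each visit to the next, at which both are defined and equal again. Their common value is therefore the same at all visits to $\nu0$ from stage $s_1$ on. Hence $Z(x)=\Gamma_k(T;x)[s_1]$.
\cqed

It remains to prove (3). Let $V_0=W_{i_0}$ and $V_1=W_{i_1}$ be as assumed there, and let $\tau\sqsubseteq f$ be the supervisor for $T_g$, $W_{i_0}$ and~$W_{i_1}$. Every number enumerated by a worker of $\tau$ receives a colour, and this colour is $d$ if and only if the number lies in~$V_d$. As $\tau$ is visited infinitely often, every attempt of every worker of $\tau$ is eventually closed. In particular, $\tau0\sqsubseteq f$.

\claim{6} $Y_\tau\leqw V_d$ for both $d<2$.

\cproof
Let $m$ be a test reserved for a worker of~$\tau$; no other number can lie in~$Y_\tau$. Using the oracle, find a stage $s$ with $V_d\res(m+1)\subseteq T[s]$. If $m\notin T[s]$, then neither $m$ nor a smaller slot released after it can have the colour~$d$, so $m\notin Y_\tau$. If $m\in T[s]$, follow the construction until the attempt opened by $m$ has been closed and the numbers enumerated in it have colours. This decides whether $m\in Y_\tau$.
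\cqed

By the assumption in (3) there is a $k$ with $Y_\tau=\Gamma_k(A)$. Let $\sigma\sqsubseteq f$ be the worker of $\tau$ for~$\Gamma_k$, and let $(\sigma,b)$ be its last run. If this run opened only finitely many attempts, the three conditions for opening another one would hold at all sufficiently late visits. So it opens infinitely many attempts, say at the stages $t_0<t_1<\cdots$. Call attempt $q$ \emph{clean} if
\[ A[t_{q+1}]\res t_q=A[t_q]\res t_q . \]

\claim{7} Infinitely many attempts are clean. A slot released in a clean attempt has the same colour as the test of that attempt.

\cproof
If attempt $q$ is not clean, then some $\mathcal P_y$ with $y<b+\lfloor q/2\rfloor$ acts at one of the stages $t_q,\ldots,t_{q+1}-1$. Each $\mathcal P_y$ acts at most once. So for every~$n$, at most $b+n$ of the first $2n$ attempts fail to be clean, which gives the first assertion.

We have $\Gamma_k(A;m_q)[t_q]=Y_\tau[t_q](m_q)=0$. If attempt $q$ is clean, then this computation is still present at stage $t_{q+1}$, and hence $m_q\notin Y_\tau[t_{q+1}]$. By that stage attempt $q$ has been closed and its numbers have colours. So these colours agree.
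\cqed

\claim{8} For all $d<2$ and $x\in\IN$, at most $b+x$ slots in $I_{d,x}$ receive the colour $1-d$.

\cproof
Suppose that such a slot is released in attempt $q$ at stage~$s$. The test $m_q$ has the colour~$d$, so the attempt is not clean by Claim~7. On the other hand, $A[s]\res t_q=A[t_q]\res t_q$, and the restraint $t_q$ of rank $b+x$ is imposed at stage~$s$. Hence some $\mathcal P_y$ with $y<b+x$ acts at one of the stages $s,\ldots,t_{q+1}-1$. Different slots are released in different attempts and thus yield different numbers~$y$.
\cqed

By Claim~7 there is a $d<2$ such that infinitely many clean attempts have a test of colour~$d$. We show that every item is eventually $d$-served. Otherwise let $x$ be the first item that is not. From some stage on, $x$ is the current $d$-item. No slot in $I_{d,x}$ receives the colour~$d$, so by Claim~8 one of its $b+x+1$ slots never enters~$T$. But then a new slot from $I_{d,x}$ is released in every sufficiently late clean attempt whose test has the colour~$d$. This is impossible, as $I_{d,x}$ is finite.

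Slots in $I_{d,x}$ are released only if $x$ is an item. We conclude that, for all $n$ and~$c$,
\[ n\in X_{g,c}\iff I_{d,4n+c}\cap V_d\neq\emptyset . \]
Since $I_{d,4n+c}\subseteq B_{g,c}$, this proves~(3).
\end{proof}

\section{Biinterpretability}
\label{section:biinterpretability}

In this section we prove Theorem~\ref{theorem:main}. As in the work of Slaman and Soskova~\cite{SS}, we first define an enumeration of a small set of degrees and then extend it to the whole structure. For us the small set is the interval below the degree of the set $A$ from Theorem~\ref{theorem:tags}.

Given an index of a c.e.\ set $W$, we can compute the following uniformly c.e.\ sequences of sets reducible to~$W$:
\begin{itemize}
\item the sequence $(N_e)_e$ that Lemma~\ref{lemma:independent} provides for~$W$;
\item the sets $M_e:=\bigoplus_{i\in D_e}N_i$, where $D_e$ is the finite set with $e=\sum_{i\in D_e}2^i$;
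\item a list $(L_e)_e$ of all c.e.\ sets reducible to~$W$;
\item a list $(Q_e)_e$ of all c.e.\ sets that are reducible to both $N_i$ and $N_j$ for some $i\neq j$.
\end{itemize}
The last two come from Lemma~\ref{lemma:listing}. We give each of the resulting quadruples three tags, by applying Theorem~\ref{theorem:tags} to the family defined by
\[ (X_{3e+j,c})_{c<4}:=(N_e,M_e,L_e,Q_e)\qquad(e\in\IN,\ j<3). \]
An index of $A$ is obtained computably from the index of~$W$. By the Recursion Theorem we may therefore assume that $W=A$. As $A$ permits promptly, it is undecidable, so no $N_e$ is reducible to the join of the others.

Let $\dg a:=\deg A$, and let
\[ \tup x_e:=(\dg n_e,\dg m_e,\dg l_e,\dg q_e) \]
be the quadruple of the degrees of $N_e,M_e,L_e,Q_e$. All of its entries lie below~$\dg a$. For $j<3$ let $F_j:=\{3e+j\colon e\in\IN\}$ and $\dg t_{j,c}:=\deg T_{F_j,\{c\}}$. Our tuple $\tup p$ of parameters consists of $\dg a$ and the twelve degrees~$\dg t_{j,c}$.

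\begin{prop}
\label{prop:coding}
The relation $\{\tup x_e\colon e\in\IN\}$ is definable in $\R$ from~$\tup p$.
\end{prop}

\begin{proof}
Let $\mathcal Q$ be the ideal generated by the degrees $\dg q_e$. It consists exactly of the common lower bounds of $\dg t_{0,3}$ and~$\dg t_{1,3}$. Indeed, one inclusion is Theorem~\ref{theorem:tags}~(2), and the other holds since $Q_e\leqw T_{3e+j,3}$ for all $e$ and~$j$. So $\mathcal Q$ is definable from~$\tup p$. For any~$e$, every generator of $\mathcal Q$ lies below some $\dg n_i$ with $i\neq e$. Hence $\dg n_e\notin\mathcal Q$.

Call a pair $(\tup u,\tup v)$ of quadruples of degrees a \emph{$j$-cut} if
\begin{itemize}
\item $\dg t_{j,c}\leq\dg u_c\vee\dg v_c$ for all $c$, and
\item every common lower bound of $\bigvee_c\dg u_c$ and $\bigvee_c\dg v_c$ lies below~$\dg a$.
\end{itemize}
Let $\mathcal D$ be the set of all quadruples $\tup z=(\dg z_0,\ldots,\dg z_3)$ such that $\dg z_0\notin\mathcal Q$ and such that, for every $j<3$ and every $j$-cut $(\tup u,\tup v)$, we have $\tup z\leq\tup u$ or $\tup z\leq\tup v$. This set is definable from~$\tup p$.

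\claim{1} $\tup x_e\in\mathcal D$ for every $e$.

\cproof
Let $(\tup u,\tup v)$ be a $j$-cut, and let $g:=3e+j$. By Lemma~\ref{lemma:distributive}, each $T_{g,c}$ is the disjoint union of c.e.\ sets $V_{0,c}$ and $V_{1,c}$ with $\deg V_{0,c}\leq\dg u_c$ and $\deg V_{1,c}\leq\dg v_c$. The sets $V_d:=\bigcup_cV_{d,c}$ satisfy the assumption of Theorem~\ref{theorem:tags}~(3), and $V_d\cap B_{g,c}=V_{d,c}$. So $\tup x_e\leq\tup u$ or $\tup x_e\leq\tup v$.
\cqed

\claim{2} Every $\tup z\in\mathcal D$ lies below some $\tup x_e$.

\cproof
Fix $e$ for the moment. For $j<3$ define
\[ \dg u^j_c:=\deg T_{3e+j,c}\quad\text{and}\quad \dg v^j_c:=\deg T_{F_j\setminus\{3e+j\},\{c\}} . \]
All $X_{g,c}$ are reducible to~$A$, so $(\tup u^j,\tup v^j)$ is a $j$-cut by Theorem~\ref{theorem:tags}~(2) with $H=\{0,1,2,3\}$. Thus $\tup z\leq\tup u^j$ or $\tup z\leq\tup v^j$ for each $j<3$, and one of these alternatives holds for two different values of~$j$. We apply Theorem~\ref{theorem:tags}~(2) again, now with $H=\{c\}$. If the first alternative holds twice, we obtain $\tup z\leq\tup x_e$. If the second holds twice, we obtain that
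\begin{equation}
\label{eq:others}
\dg z_0\text{ lies below a finite join of degrees }\dg n_i\text{ with }i\neq e. \tag{$\dagger$}
\end{equation}

Suppose that \eqref{eq:others} holds for every~$e$. By Lemma~\ref{lemma:distributive} we can write $\dg z_0=\dg w_0\vee\dots\vee\dg w_m$ with $\dg w_e\leq\dg n_e$. By \eqref{eq:others} and the same lemma, each $\dg w_e$ is a finite join of degrees that lie below both $\dg n_e$ and some $\dg n_i$ with $i\neq e$. Hence $\dg z_0\in\mathcal Q$, contrary to the definition of~$\mathcal D$.
\cqed

The quadruples $\tup x_e$ are pairwise incomparable, because their first entries are. By the two claims they are exactly the maximal elements of~$\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
In this proof, ``definable'' means definable from~$\tup p$. By Proposition~\ref{prop:coding}, the set $\mathcal N:=\{\dg n_e\colon e\in\IN\}$ and the maps $\dg n_e\mapsto\dg m_e$ and $\dg n_e\mapsto\dg l_e$ are definable. By the independence of the $\dg n_e$,
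\[ \dg n_i\leq\dg m_e\iff i\in D_e . \]
So the relation $i\in D_e$ is definable on~$\mathcal N$. With this relation, $\IN$ is Ackermann's copy of the hereditarily finite sets. In that structure the finite ordinals with their arithmetic are definable, and so is the bijection that sends each set to its numerical code (see, for instance, Kaye and Wong~\cite{KW}). Therefore the operations $(\dg n_i,\dg n_j)\mapsto\dg n_{i+j}$ and $(\dg n_i,\dg n_j)\mapsto\dg n_{i\cdot j}$ are definable, and every arithmetical relation between numbers can be expressed on~$\mathcal N$.

It remains to define the map $\dg n_e\mapsto\deg W_e$. We claim that $\dg x=\deg W_e$ if and only if there are numbers $e_0,e_1$ and degrees $\dg y_0,\dg y_1$ such that
\begin{itemize}
\item[(i)] $\deg W_{e_0}$ and $\deg W_{e_1}$ are $\dg a$-closed and have the join $\deg W_e$;
\item[(ii)] $\dg y_0$ and $\dg y_1$ are $\dg a$-closed and have the join $\dg x$;
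\item[(iii)] for all $d<2$ and $i\in\IN$, we have $\dg l_i\leq\dg y_d\iff L_i\leqw W_{e_d}$.
\end{itemize}
If $\dg x=\deg W_e$, such numbers and degrees exist by Theorem~\ref{theorem:splitting}. Conversely, (i)--(iii) imply that $\dg y_d$ and $\deg W_{e_d}$ are $\dg a$-closed and have the same lower bounds in $[\dg 0,\dg a]$. So they are equal for both~$d$, and $\dg x=\deg W_e$.

The relation $W_i\leqw W_j$ is arithmetical. Hence (i) is an arithmetical condition on $e,e_0,e_1$, and the right-hand side of (iii) is an arithmetical condition on $i$ and~$e_d$. Both can be expressed on~$\mathcal N$. Condition~(ii) is first-order in~$\dg a$, and the left-hand side of (iii) is expressed using the map $\dg n_i\mapsto\dg l_i$.
\end{proof}

\section{Definability and Automorphisms}
\label{section:consequences}

We finish by drawing the consequences of Theorem~\ref{theorem:main}. The deductions follow the pattern familiar from the Turing degrees; compare Slaman and Soskova~\cite{SS}. The \emph{index set} of a relation $S\subseteq\R^n$ is the set of all $(e_1,\ldots,e_n)$ with $(\deg W_{e_1},\ldots,\deg W_{e_n})\in S$. We call $S$ \emph{arithmetical} if its index set is.

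\begin{cor}
\label{cor:definable}
For a relation $S$ on $\R$ the following are equivalent.
\begin{enumerate}
\item $S$ is arithmetical.
\item $S$ is definable from $\tup p$.
\item $S$ is definable with parameters.
\end{enumerate}
\end{cor}

\begin{proof}
For $(1)\Rightarrow(2)$, define the index set on $\mathcal N$ and take its image under $\dg n_e\mapsto\deg W_e$. The implication $(2)\Rightarrow(3)$ is trivial. For $(3)\Rightarrow(1)$, replace parameters by indices, and quantifiers over degrees by quantifiers over indices.
\end{proof}

\begin{example}
The following are definable in $\R$ from $\tup p$: the class of regainingly approximable degrees from Example~\ref{example:regaining}; the classes of degrees of low, of high, and of $K$-trivial c.e.\ sets; and the preorder that Turing reducibility induces on~$\R$. In particular, the c.e.\ Turing degrees are a quotient of $\R$ that is definable with parameters.
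\end{example}

\begin{cor}
\label{cor:base}
An automorphism of $\R$ that fixes $\tup p$ is the identity. Hence $\R$ has at most countably many automorphisms. Each of them is induced by an arithmetical function on indices.
\end{cor}

\begin{proof}
Let $\pi$ be an automorphism. With the parameters $\pi(\tup p)$, the formulas from Theorem~\ref{theorem:main} define a copy of arithmetic whose $e$-th element is $\pi(\dg n_e)$, and they define the map $\pi(\dg n_e)\mapsto\pi(\deg W_e)$. So $\pi$ is determined by $\pi(\tup p)$, which gives the first two assertions. By Corollary~\ref{cor:definable}, this map and the zero and successor of this copy are arithmetical. So is the relation $\deg W_i=\pi(\dg n_e)$, as it asserts the existence of a chain of $e$ successor steps. Therefore the relation $\deg W_j=\pi(\deg W_e)$ is arithmetical as well.
\end{proof}

\begin{theorem}\,
\label{theorem:parameter-free}
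\begin{enumerate}
\item
A relation on $\R$ is definable without parameters if and only if it is arithmetical and invariant under all automorphisms.
\item
$\R$ is a prime model of its first-order theory.
\item
$\R$ is biinterpretable with arithmetic without parameters if and only if it is rigid.
\end{enumerate}
\end{theorem}

\begin{proof}
Substitute an arbitrary tuple $\tup r$ for $\tup p$ in the formulas from Theorem~\ref{theorem:main}. It is a first-order property of $\tup r$ that they define the nonnegative part $\mathcal N_{\tup r}$ of a discretely ordered ring together with a surjection $\theta_{\tup r}\colon\mathcal N_{\tup r}\to\R$. We consider only such tuples.

\claim{1} It is a first-order property of $\tup r$ that $\mathcal N_{\tup r}$ is standard.

\cproof
The standard part of $\mathcal N_{\tup r}$ consists of the elements reached from zero by finitely many successor steps. So its index set is $\Sigma^0_k$ for some $k$ that does not depend on~$\tup r$. Let $(S_e)_e$ be a universal $\Sigma^0_k$ list of the $\Sigma^0_k$ sets. The relation $\{(\deg W_i,\dg n_e)\colon i\in S_e\}$ is arithmetical, and hence definable from~$\tup p$. Thus there is a single formula $\psi(x,\overline y)$ whose instances define, among other sets, every set of degrees with a $\Sigma^0_k$ index set. Now $\mathcal N_{\tup r}$ is standard if and only if no instance of $\psi$ defines a proper subset of $\mathcal N_{\tup r}$ that contains zero and is closed under successor.
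\cqed

Call $\tup r$ \emph{good} if $\mathcal N_{\tup r}$ is standard and, identifying it with~$\IN$,
\[ \theta_{\tup r}(i)\leq\theta_{\tup r}(j)\iff W_i\leqw W_j\qquad\text{for all } i,j. \]
The right-hand side can be evaluated in $\mathcal N_{\tup r}$, so being good is a first-order property. For a good $\tup r$, the map $\deg W_i\mapsto\theta_{\tup r}(i)$ is a well-defined automorphism. Every automorphism $\pi$ arises in this way, namely from $\tup r=\pi(\tup p)$.

\claim{2} If $S\subseteq\R^n$ is arithmetical, then the union of its images under all automorphisms is definable without parameters.

\cproof
This union consists of the tuples $(\theta_{\tup r}(e_1),\ldots,\theta_{\tup r}(e_n))$ such that $\tup r$ is good and $(e_1,\ldots,e_n)$ satisfies in $\mathcal N_{\tup r}$ an arithmetical definition of the index set of~$S$.
\cqed

Claim~2 yields one direction of (1), and the other follows from Corollary~\ref{cor:definable}. Applied to a relation with a single element, Claim~2 shows that the orbit of every tuple is definable without parameters. So $\R$ is atomic, and being countable it is prime. This proves~(2). If $\R$ is rigid, then $\tup p$ is definable without parameters by~(1), and so it can be eliminated from Theorem~\ref{theorem:main}. Conversely, if no parameters are needed there, then the proof of Corollary~\ref{cor:base} shows that $\R$ is rigid.
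\end{proof}

By Theorem~\ref{theorem:parameter-free}, regaining approximability is definable in $\R$ without parameters if and only if every automorphism preserves it. We do not know whether this is the case. Nor do we know whether Theorem~\ref{theorem:main} holds for the Solovay degrees of the left-computable numbers.

\end{document}
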